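\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\def\Z{{\bf Z}}\def\C{{\bf C}}\def\P{{\bf P}}
\def\cO{\mathscr O}\def\cD{\mathscr D}\def\cK{\mathscr K}\def\cC{\mathscr C}
\def\gg{\mathfrak g}\def\gs{\mathfrak s}\def\gl{\mathfrak{gl}}
\def\eps{\varepsilon}\def\tG{\widetilde\Gamma}\def\db{\bar\partial}
\DeclareMathOperator{\adj}{adj}\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Id}{Id}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}

\begin{document}
\title{On Gushel--Mukai threefolds with any number of nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the fibers of the extended period map for nodal complex Gushel--Mukai threefolds, with no restriction on the number or the position of the nodes. Two such threefolds have the same period exactly when their Lagrangians are equivalent or dual, so every fiber is parametrized by two surfaces. The main step is a global Torelli theorem for nodal hypersurfaces of bidegree $(2,2)$ in $\P^2\times\P^2$. This extends the theorem of Debarre, Iliev, and Manivel on general threefolds with one node.
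\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf Nodal Gushel--Mukai threefolds.} A Gushel--Mukai (GM) threefold is a 3-dimensional intersection $X$ of the cone over $G(2,5)$ with a $\P^7$ and a quadric. The smooth ones are the prime Fano threefolds of degree 10. We call $X$ {\em nodal} if it is singular and has only ordinary double points. The intermediate Jacobians of its smoothings then have a limit $\wp(X)$, the {\em period} of $X$ (\S\ref{per}). For threefolds with {\em one} node, Debarre, Iliev, and Manivel showed that a {\em general} fiber of $\wp$ consists, birationally, of two surfaces (\cite{dim}, \S7.3). We remove both restrictions.

\smallskip
\noindent{\bf Fibers of the period map.} A GM threefold is encoded by a Lagrangian $A\subset\wedge^3V_6$ and a hyperplane $V_5\subset V_6$ (\cite{dk1}). For smooth threefolds, Debarre and Kuznetsov proved that the intermediate Jacobian depends only on $A$, and is the same for the dual Lagrangian $A^\perp$ (\cite{dk2}, Theorem 1.1). Our main result (Theorem \ref{main}) is that {\em two nodal GM threefolds have the same period if and only if their Lagrangians are equivalent or dual. Every fiber is thus parametrized by dense open subsets of the two Eisenbud--Popescu--Walter surfaces attached to $A$.} The threefolds may have any number of nodes, need not be factorial, and may be double covers of a linear section of $G(2,5)$.

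\smallskip
\noindent{\bf Nodal Verra solids.} As in \cite{dim}, we pass to a hypersurface $T\subset\P^2\times\P^2$ of bidegree $(2,2)$. The argument there relies on Verra's theorem that the Prym map has degree 2 on smooth plane sextics (\cite{ver}). This theorem, Iliev's Torelli theorem (\cite{ili}), and the recent categorical version for one-nodal GM threefolds (\cite{grz}) all concern a general smooth $T$. Our $T$ is usually singular. Its discriminant sextic may be reducible, its conic bundle structures need not be flat, and its period may have no abelian part. We prove that {\em every $T$ with at most nodes is determined by its period} (Theorem \ref{torelli}).

\smallskip
\noindent{\bf Singularities of the theta divisor.} The period of $T$ defines a collection of limit theta divisors. We show that their quadric tangent cones, taken at the singular points which are not centers of symmetry, span the space $N_T$ of quadrics in the Jacobian ideal of $T$. A study of syzygies then recovers $T$ from $N_T$ (Theorem \ref{reco}). The use of tangent cones goes back to \cite{am}, and to \cite{deb}, \cite{ver}, and \cite{ili} for Prym varieties. The singular points which produce enough quadrics are the limits of Verra's exceptional singularities. We do not address the conjectures of \cite{dim}, \S8, on the full singular locus.

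\section{Notation}

$\bullet$ $V_m$ is a complex vector space of dimension $m$. The spaces $U_1$ and $U_2$ have dimension 3, $V=U_1\otimes U_2$, and $\gg=\gl(U_1)\oplus\gl(U_2)$. The Segre variety is $\Sigma\subset\P(V)$, and $I\subset S^2V^\vee$ is the space of quadrics containing it.

$\bullet$ A {\em Verra solid} is a hypersurface $T=\{F=0\}\subset\Sigma$ of bidegree $(2,2)$ with at most nodes. The space $N_T\subset S^2V^\vee$ consists of the quadrics whose restriction to $\Sigma$ lies in $\gg F$. Its zero scheme is $\Sing T$.

$\bullet$ We write $F(x,y)={}^tyq(x)y$, $f=\det q$, and $\Gamma=\{f=0\}\subset\P^2=\P(U_1)$. The {\em corank} of a point $p$ is that of $q(p)$. The adjugate of a matrix is denoted by $\adj$.

$\bullet$ For a Lagrangian $A\subset\wedge^3V_6$, the scheme $Z_A$ is $\P(A)\cap G(3,V_6)$, and $Y_A$ is the set of hyperplanes $V_5$ such that $\dim(A\cap\wedge^3V_5)\ge2$ (this is $Y^{\ge2}_{A^\perp}$ in \cite{dk2}). Two Lagrangians are {\em equivalent} if they correspond under an isomorphism of the underlying 6-dimensional spaces.

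\section{The threefolds $T$ and $X$}

\subsection{The double cover $\tG\to\Gamma$}\label{cover}
The inverse image in $T$ of a general line is smooth, so $\Gamma$ is a reduced sextic. Its dualizing sheaf is $\omega=\cO_\Gamma(3)$. Define $\eta$ by
\begin{equation}\label{eta}
0\to U_2\otimes\cO(-4)\xrightarrow{\ q\ }U_2^\vee\otimes\cO(-2)\to\eta\to0.
\end{equation}
The matrix $\adj q$ gives a perfect pairing $\eta\otimes\eta\to\cO_\Gamma$. It defines a double cover $\pi:\tG={\rm Spec}(\cO_\Gamma\oplus\eta)\to\Gamma$, with involution $\sigma$. We have $H^0(\eta(1))=H^1(\eta(2))=0$ and
$$H^1(\eta)=V,\quad H^1(\eta(1))=U_2,\quad H^0(\eta(2))=U_2^\vee,\quad H^0(\eta\otimes\omega)=V^\vee.$$
The symmetric square of (\ref{eta}) is
\begin{equation}\label{sym}
0\to\wedge^2U_2\otimes\cO(-2)\to\gl(U_2)\otimes\cO\to S^2U_2^\vee\otimes\cO(2)\to (S^2\eta)(6)\to0.
\end{equation}
It is exact away from the finitely many points of corank $\ge2$, hence everywhere by the acyclicity lemma. The kernel of the multiplication map $\mu:S^2V^\vee\to H^0((S^2\eta)(6))$ therefore consists of the quadrics which restrict to elements of $\gl(U_2)F$. In particular, $\ker\mu\subset N_T$.

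The sheaf $S^2\eta$ has torsion at the points of corank $\ge2$. By (\ref{sym}), it is torsion-free on the total curve of any family over a reduced Cohen--Macaulay base $S$ for which these points have codimension 3 in $\P^2\times S$.

\subsection{The nodes of $T$}
We write the nodes as $o=x_o\otimes y_o$. No three are collinear, since $\Sing T$ is cut out by quadrics. Over a point $p$ there are at most two nodes, unless $T$ contains the plane $\{p\}\times\P^2$, which then contains four (\S\ref{local}).

\begin{lemm}\label{nodes}
{\rm a)} If $\sum_oc_o\,x_o^2\otimes y_o=0$, the partial sum over the nodes above any given point is zero. In particular, the nodes impose independent conditions on forms of bidegree $(2,2)$.

{\rm b)} A plane which contains four nodes is contained in $\Sigma$.
\end{lemm}

\begin{proof}
a) Take general local coordinates $u_1,u_2$ at $p$. For $y\in\ker q(p)$, write $qy=u_1l_1+u_2l_2$. Then $r_y=l_1/u_2=-l_2/u_1$ is a meromorphic section of $\eta$. By the Koszul resolution of $p$, the coboundary of its polar part in $H^1(\eta(-1))\subset S^2U_1\otimes U_2$ is $p^2\otimes y$, up to a nonzero factor depending only on the coordinates.

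If $p\otimes y$ is a node, ${}^tyqy\in\mathfrak m_p^2$ and $l_1(y)\in\mathfrak m_p$. The determinant of $q$ bordered by $l_1$, which is $-{}^tl_1(\adj q)l_1$, is then in $\mathfrak m_p^2$. Thus $r_y^2$ is bounded on $\Gamma$.

A relation as in the statement therefore gives a meromorphic section of $\eta(-1)$, with the corresponding polar parts, whose square is regular on the normalization of $\Gamma$. This square is a section of $\cO(-2)$, so it is zero. All the polar parts then vanish.

b) Four coplanar nodes satisfy a relation with nonzero coefficients. If the $x_o$ span $U_1$, it forces the $y_o$ to be proportional, and we are done. The same holds with the factors exchanged. Otherwise, the nodes lie on a conic in some $\P^1\times\P^1\subset\Sigma$. The partial derivatives of $F$ have degree 3 on this conic, so they vanish on it. This is absurd.
\end{proof}

\subsection{The Lagrangian of $T$}\label{lag}
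The following correspondence is known (compare \cite{og} and \cite{ikkr}). Let $w_0\in Z_A$ correspond to $U_1\subset V_6$. Choose a complement $U'$ and set $U_2=\wedge^2U'$. Then $\wedge^3V_6=\C w_0\oplus V^\vee\oplus V\oplus\C$. In the corresponding coordinates $(c,\psi,v,c')$, where $\psi$ and $v$ are $3\times3$ matrices, the Pl\"ucker equations are
\begin{equation}\label{plu}
\adj\psi=cv,\qquad\adj v=c'\psi,\qquad v\psi=\psi v=cc'\Id.
\end{equation}
The point $w_0$ is isolated and reduced in $Z_A$ if and only if $A=\{(c,\Phi(v),v,0)\}$ for a symmetric map $\Phi:V\to V^\vee$. Changing $U'$ adds an arbitrary element of $I$ to the quadric $\tr(\Phi(v)v)$. The pair $(A,w_0)$ is therefore equivalent to the data of the hypersurface $T_{A,w_0}$ which this quadric cuts on $\Sigma$. Exchanging the factors of $\Sigma$ replaces $A$ with $A^\perp$.

On $A$, the last two groups of equations (\ref{plu}) span $N_T$. Once they hold and $v\ne0$, the first group has a unique solution $c$. Projection from $w_0$ thus gives an isomorphism of schemes $Z_A\smallsetminus\{w_0\}\simeq\Sing T$, which we write $w_o\mapsto o$. In particular, {\em $T_{A,w_0}$ is a Verra solid if and only if $Z_A$ is finite and reduced.} For $x\in U_1$, we also have
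\begin{equation}\label{ker}
\bigl(A\cap(x\wedge\wedge^2V_6)\bigr)/\C w_0=x\otimes\ker q(x).
\end{equation}

We call a hyperplane $V_5$ {\em good} if $K=A\cap\wedge^3V_5$ has dimension 2 and contains no decomposable vector.

\begin{lemm}\label{good}
Assume that $Z_A$ is finite, reduced, and nonempty.

{\rm a)} The squares $w^2\in S^2A$, for $w\in Z_A$, are independent. No four points of $Z_A$ are coplanar.

{\rm b)} $Y_A$ is a surface, in which the good hyperplanes are dense. Near a good hyperplane, the family of the $Y_A$ is smooth over the Lagrangian Grassmannian.
\end{lemm}

\begin{proof}
a) The first statement follows from Lemma \ref{nodes}.a). Suppose that $w_1+w_2=w_3+w_4$. As $A$ is isotropic and $Z_A$ contains no line, this vector is $x\wedge\alpha$ with $\alpha\in\wedge^2(V_6/x)$ of rank 4. The four points lie on the quadric $G(2,4)$ determined by $\alpha$. Their plane then meets $Z_A$ in a conic, which is absurd.

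b) The Lagrangian degeneracy locus $Y_A$ has dimension $\ge2$ at each of its points. By (\ref{ker}) applied to $A^\perp$, it meets each of the finitely many planes $\{V_5\mid w\in\wedge^3V_5\}$ along a sextic curve.

Away from these planes, $K$ is a space of skew forms of rank 4 on $V_5$. Locally, $Y_A$ is the corank $\ge2$ locus of a family of quadratic forms on $K$, whose derivative is given by the five Pl\"ucker quadrics of $G(3,V_5)$. These quadrics send a skew form to its kernel, and map each line of $\P(K)$ isomorphically onto a conic (\cite{dim}, \S3.1). They span $S^2K^\vee$ if $\dim K=2$. They span at least a 4-dimensional space if $\dim K\ge3$, because a net of conics cannot embed a plane. This last case therefore occurs in dimension $\le1$.
\end{proof}

\subsection{The Lagrangian of $X$}\label{lagX}
Let $V_8\subset\C\oplus\wedge^2V_5$, and let $x\mapsto\bar x$ be the projection to $\wedge^2V_5$. Let $W$ be the intersection of $\P(V_8)$ with the cone over $G(2,V_5)$, and let $X=W\cap\Omega$ be a GM threefold with at most nodes. It misses the vertex, where the cone is not a local complete intersection.

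Set $V_6=\C v_0\oplus V_5$, so that $\wedge^3V_6=(\wedge^2V_5)^\vee\oplus\wedge^2V_5$. The Lagrangian of $X$ (\cite{dk1}, \S3) is
$$A=\{(\xi,\bar x)\mid x\in V_8,\ \xi|_{V_8}=\Omega(x,\cdot)\}.$$
The space $V_6$ is that of the quadrics containing $X$, with $v_0=\Omega$, and $A$ does not depend on the choice of $v_0$. The dimension of $A\cap\wedge^3V_5$ is 2 or 3, and the pair $(A,V_5)$ determines $X$. We write $X=X_{A,V_5}$.

\begin{prop}\label{dict}
If $X$ has at most nodes, $Z_A$ is finite and reduced, and there is a natural surjection $\Sing X\to Z_A$. Conversely, if $Z_A$ is finite and reduced and $V_5$ is good, $X_{A,V_5}$ is a threefold with singular scheme $Z_A$.
\end{prop}

\begin{proof}
A vector $(\xi,\bar x)$ with $\bar x\ne0$ is decomposable if and only if $\bar x$ is decomposable and $\xi$ is conormal to $G(2,V_5)$ at $\bar x$. Over the locus where $W$ is a transverse intersection, the scheme of such vectors in $A$ is thus the critical scheme of $\Omega$ on the affine cone over $W$. This is the cone over $\Sing X$. If $V_5$ is good, $W$ is smooth, and the converse statement follows.

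Assume that $X$ has at most nodes. At a node, the differentials of the equations of $X$ satisfy a unique relation. If it involves $\Omega$, then $W$ is transverse there. By the above, these nodes account for all the decomposable vectors with $\bar x\ne0$, and they give reduced points of $Z_A$.

Otherwise, the relation is a decomposable vector $\xi\in\wedge^3U_3\subset\wedge^3V_5$ which vanishes on $V_8$. Conversely, all points of $Z_A$ with $\bar x=0$ are of this form. Fix one. The space $L=\{x\in V_8\mid\bar x\in\wedge^2U_3\}$ has dimension $\ge2$, and $W$ is singular along $\P(L)$. Since $X$ has only nodes, $\P(L)$ is a line transverse to $\Omega$.

Let $(\xi',\bar x)\in A$ be tangent to the cone over $G(3,V_6)$ at $\xi$. Then $x\in L$ and $\xi'$ vanishes on $\wedge^2U_3$, so $\Omega(x,L)=0$ and $x=0$. Now $\xi'$ vanishes on the 9-dimensional space $\overline V_8+\wedge^2U_3$, so it is proportional to $\xi$. The point $\xi$ is therefore reduced.
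\end{proof}

\section{Reconstructing the threefold $T$}

\begin{theo}\label{reco}
Let $T\subset\Sigma$ and $T'\subset\Sigma'$ be Verra solids in two Segre varieties of $\P(V)$. If $N_T=N_{T'}$, then $\Sigma=\Sigma'$ and an automorphism of $\Sigma$ maps $T$ to $T'$.
\end{theo}

The two solids have the same nodes. Let $V=U'_1\otimes U'_2$ be the decomposition defined by $\Sigma'$, and set $\gs=\mathfrak{sl}(U'_1)\oplus\mathfrak{sl}(U'_2)$. The quadrics containing $\Sigma'$ are the derivatives $P_z$, for $z\in V$, of the determinant for this decomposition. They satisfy $P_{gv}(v)=0$ for $g\in\gs$.

Let $A$ be the Lagrangian of $T$. Since $P_z\in N_T$, it is the restriction to $A$ of a Pl\"ucker quadric
$$\widehat P_z=\tr(\psi\cdot\xi(z)v)+(\hbox{an element of $I$})+c'\cdot(\hbox{a linear form}),$$
where $\xi(z)\in\gg$. We choose it linearly in $z$. For $v$ in the affine cone $\widehat\Sigma$, set $\rho_g(v)=\xi(gv)v\in T_v\widehat\Sigma$. As $\xi(z)F=2P_z|_\Sigma$, we have $dF(\rho_g)=0$.

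\begin{lemm}\label{van1}
If $T'$ contains at most three planes from each ruling of $\Sigma'$, all the $\rho_g$ vanish at the nodes.
\end{lemm}

\begin{proof}
Let $A^+\supset A$ be a general subspace of dimension 11, in which $A$ has equation $\lambda=0$. The finite scheme $Z^+=\P(A^+)\cap G(3,V_6)$ is reduced at the points of $Z_A$. It is arithmetically Gorenstein, with canonical module $\cO(3)$. Hence some linear form on $H^0(\cO_{Z^+}(3))$ kills all cubics and has a nonzero coefficient $c_w$ at each $w\in Z_A$.

On $A^+$, the cubic $\widehat P_{gv}(c,\psi,v,c')$ is $\lambda$ times a quadric. This quadric vanishes on $Z^+\smallsetminus Z_A$ and at $w_0$. Multiplying it by all linear forms, we obtain
\begin{equation}\label{rel}
\sum_o\chi_o(go)\,w_o=0,\qquad\hbox{where }\chi_o(z)=c_{w_o}\frac{\partial\widehat P_z}{\partial\lambda}(w_o).
\end{equation}
We claim that all the coefficients vanish.

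Write $o=x_o\otimes y_o$ in $\Sigma'$, and set $a_o=\chi_o(\cdot\otimes y_o)$ and $b_o=\chi_o(x_o\otimes\cdot)$. Then $a_o(x_o)=b_o(y_o)$. Projecting (\ref{rel}) to $V$ for all $g\in\mathfrak{sl}(U'_1)$ shows that $\sum a_o\otimes x_o\otimes x_o\otimes y_o$ lies in $\Id\otimes V$. Being symmetric in the two middle factors, it is zero. We now apply Lemma \ref{nodes}.a) to $T'$. It gives $a_o=0$ unless $o$ lies in a plane $\Pi=\{p_\Pi\}\times\P^2\subset T'$. In that case $a_o=r_oa_\Pi$, where $\sum_{o\in\Pi}r_oo=0$ is the relation between the four nodes. The same holds for $b_o$ and the other ruling.

By Lemma \ref{good}.a), $\sum_{o\in\Pi}r_ow_o=\kappa_\Pi w_0$ with $\kappa_\Pi\ne0$. So (\ref{rel}) says that $\sum_\Pi\kappa_\Pi a_\Pi\otimes p_\Pi$ is a scalar matrix. The points $p_\Pi$ are independent, since three collinear ones would make $F'$ reducible. If the scalar were nonzero, we would have $a_\Pi(p_\Pi)\ne0$, hence $b_o\ne0$ at the four nodes of $\Pi$. This would give four planes in the other ruling. Therefore all $a_o$ vanish, and likewise all $b_o$. This proves the claim.

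The quadric $P_{go}$ is singular at $o$. The differential of $\widehat P_{go}$ at $w_o$ thus vanishes on $A$, and on $A^+$ by the claim. It also vanishes on the tangent space to the Grassmannian, so it is zero. Its $\psi$-component is $\rho_g(o)$.
\end{proof}

\begin{lemm}\label{van2}
If all the $\rho_g$ vanish at the nodes, they vanish identically.
\end{lemm}

\begin{proof}
Let $\cD$ be the bundle on $\Sigma$ with fibers ${\rm Hom}(\C v,T_v\widehat\Sigma)$. It is the Atiyah extension of $T_\Sigma$ by $\cO$, and $\rho_g$ is a section of $\cD(1)$. Let $\cK_j=(\wedge^j\cD)(-2j)$ be the Koszul complex of $dF:\cD(-2)\to\cO$. Near a node, $dF$ is $(0,z_1,\dots,z_4)$ in a suitable frame, where the $z_i$ are coordinates. The complex is therefore exact in degrees $\ge2$, and $\rho_g$ is locally a boundary.

We have $\cK_3(3)=\wedge^2\cD^\vee$, $\cK_4(3)=\cD^\vee(-2)$, and $\cK_5(3)=\cO(-4)$. The K\"unneth formula and the injectivity of the Lefschetz map $H^{1,1}(\Sigma)\to H^{2,2}(\Sigma)$ give
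$$H^{j-2}(\cK_j(3))=H^{j-3}(\cK_j(4))=0\qquad\hbox{for }j\in\{3,4,5\}.$$
It follows that $H^0(\cK_2(4))\to H^0(\cK_1(4))$ is injective, and that $\rho_g$ is the boundary of some $k(g)\in H^0(\cK_2(3))=V$, linear in $g$. Here $x\otimes y\in V$ stands for the bivector $\partial_x\wedge\partial_y$.

The bundle $\cD$ is the quotient of $U_1\otimes\cO(1,0)\oplus U_2\otimes\cO(0,1)$ by the difference $E_1-E_2$ of the Euler fields. The kernel of the map $V\otimes V^\vee\to H^0(\wedge^2\cD)$ consists of those $(\xi_1+\xi_2)\wedge(E_1-E_2)$, with $(\xi_1,\xi_2)\in\gg$, for which $\xi_1\wedge E_1=\xi_2\wedge E_2=0$. This kernel is $\C\Id$.

View $V$ as a space of matrices by means of $\Sigma'$, with $(g_1,g_2)v=g_1v-vg_2$. For $\varphi$ invertible, let $g_\varphi(v)\in\gs$ be the traceless part of $(v\varphi,\varphi v)$. Then $g_\varphi(v)v=0$, so $\rho_{g_\varphi(v)}(v)=0$. The endomorphism $k\circ g_\varphi$ of $V$ is therefore scalar. It kills $\varphi^{-1}$, so it is zero. Since the $g_\varphi(v)$ span $\gs$, we get $k=0$.
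\end{proof}

\begin{proof}[Proof of the theorem]
Suppose first that $T'$ contains four planes from one ruling. Any three of them span $\P(V)$, and they lie in $\Sigma$ by Lemma \ref{nodes}.b). Both $\Sigma$ and $\Sigma'$ are then the union of the planes which meet all four, so they are equal.

In the remaining case, the $\rho_g$ vanish by the two lemmas. Assume $\Sigma\ne\Sigma'$. For $v\notin\widehat\Sigma'$, the space $\gs v$ is the hyperplane $\{z\mid P_z(v)=0\}$. Hence there is a rational vector field $\xi_0$ on $\widehat\Sigma$ such that $\xi(z)=P_z\,\xi_0$ for all $z$.

If $\xi_0$ is radial, the $P_z|_\Sigma$ are all multiples of $F$. Otherwise, on one of the factors $\P^2$, the $\xi(z)$ induce pointwise proportional vector fields which are not all zero. They lie in a subsheaf $\cO(e)\subset T_{\P^2}$, with $e\le1$. Up to a common factor, the $P_z|_\Sigma$ are then forms of degree $e$ on this plane.

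In both cases, the adjugate map for $\Sigma'$ sends $\Sigma$ onto a dense subset of a linear space, with positive-dimensional fibers. It is injective on invertible matrices, so this linear space consists of matrices of rank 1. They have a common kernel or a common image. Since $v\adj v=(\adj v)v=0$ on $\Sigma$, the variety $\Sigma$ is degenerate, which is absurd.

Thus $\Sigma=\Sigma'$ and $\gg F=\gg F'$. We conclude as in \cite{don}. For all but finitely many $t$, the form $F_t=F+t(F'-F)$ satisfies $\gg F_t=\gg F$, and this space contains $dF_t/dt$. These $F_t$ therefore lie in a single orbit.
\end{proof}

\section{The extended period map}

\subsection{Periods}\label{per}
Let $Y$ be a nodal GM threefold or a Verra solid. Let $B$ be a small ball, centered at $Y$, in the space of pairs $(V_8,\Omega)$ or of forms $F$. The nodes persist along distinct smooth hypersurfaces $\{\eps_i=0\}$, with complement $B^\circ$. The monodromy on $H^3(Y_b,\Z)$ is generated by the commuting Picard--Lefschetz transvections $\Id+N_i$. In a symplectic basis whose first half spans a lattice containing the vanishing cycles, the period matrix is
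$$\tau(b)=\tau_0(b)+\sum_i\frac{\log\eps_i}{2\pi{\rm i}}\,d_i\,{}^td_i.$$
Here $d_i$ is the integral vector of the $i$th vanishing cycle, and $\tau_0$ is holomorphic on $B$ (\cite{sch}).

The {\em period} $\wp(Y)$ is the isomorphism class of the associated nilpotent orbit. It consists of the symplectic lattice, the cone spanned by the $N_i$, and the limit Hodge filtration modulo $\exp(\sum\C N_i)$. In matrices, the last item is $\tau_0(0)$ modulo the span of the $d_i{}^td_i$. For one node, $\wp(X)$ is the boundary point used in \cite{dim}, \S7.3.

\begin{prop}\label{XT}
{\rm a)} The period of a nodal GM threefold depends only on its Lagrangian $A$, and is the same for $A^\perp$.

{\rm b)} If nodal GM threefolds with Lagrangians $A$ and $A'$ have the same period, so do $T_{A,w}$ and $T_{A',w'}$ for some $w\in Z_A$ and $w'\in Z_{A'}$.
\end{prop}

\begin{proof}
Two families of principally polarized abelian varieties over the same smooth base, whose general fibers are isomorphic, become isomorphic on a finite \'etale cover. In particular, they have the same logarithms of monodromy and the same limits. We use this twice.

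a) Choose a good hyperplane for $A$, or for $A^\perp$. By Lemma \ref{good}.b), it deforms with the Lagrangian $A_b$ of $X_b$ and defines a second family $(X'_b)_{b\in B}$. The smooth fibers $X_b$ and $X'_b$ have isomorphic intermediate Jacobians (\cite{dk2}, Theorem 1.1). By Proposition \ref{dict}, the two families have the same discriminant, and both have a single node at a general point of each of its branches. Each node of $X'_0$ persists along some branch. The two cones are therefore the same, and $\wp(X)=\wp(X'_0)$.

b) By a), we may assume that the hyperplanes are good. By Lemma \ref{good}.b), the map from $\GL(V_6)\times B$ to the Lagrangian Grassmannian is then a submersion. The Lagrangians which contain a decomposable vector near $w$ form a smooth hypersurface with conormal vector $w^2$. By Lemma \ref{good}.a), the functions $\eps_w$ are thus part of a coordinate system on $B$.

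At a general point $b$ of $\{\eps_w=0\}$, the threefold $X_b$ is a general one-nodal threefold. The limit Hodge structure on $\ker N_w$, modulo the saturation of ${\rm im}\,N_w$, is that of the blow-up of its node. By \cite{dim}, \S7.1, it corresponds to the Prym variety of a double cover of a sextic $\Gamma_6$, which lies in the net of quadrics containing $X_b$ and singular at the node. If $\eta_6$ defines this cover, the vertices of the projected quadrics embed $\Gamma_6$ by $\eta_6(3)$ (\cite{dim}, Theorem 6.1).

By \S\ref{lagX}, the kernel of a quadric $x\in V_6\smallsetminus V_5$ is the image of $A_b\cap(x\wedge\wedge^2V_6)$. By (\ref{ker}), the net is $\P(U_1)$, we have $\Gamma_6=\Gamma$, and the curve of vertices is a linear projection of the curve $\{x\otimes\ker q(x)\}$. The latter is embedded by $\eta(3)$. Both curves have degree 18, so $\eta_6=\eta$, and the Prym variety is $J(T_{A_b,w})$ (\cite{bea}).

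It follows that $\wp(T_{A,w})$ is the nilpotent orbit which $\wp(X)$ induces on this subquotient. It remains to choose $w$ and $w'$ so that $N_w$ and $N_{w'}$ span corresponding extremal rays.
\end{proof}

\subsection{Limit theta functions}\label{lim}
From now on, $Y=T$ is a Verra solid with nodes $o_1,\dots,o_k$. By Lemma \ref{nodes}.a), the $\eps_i$ are part of a coordinate system on $B$. The $d_i$ are primitive, because the vanishing cycles of $|\cO_\Sigma(2,2)|$ are conjugate and generate the third homology group.

For $\nu\in\Z^k$, consider the following holomorphic function on $B\times\C^9$:
$$\theta_\nu(b,z)=\sum_{n\in\Z^9}e^{\pi{\rm i}\,{}^tn\tau_0(b)n+2\pi{\rm i}\,n\cdot z}\prod_i\eps_i^{(d_i\cdot n-\nu_i)(d_i\cdot n-\nu_i-1)/2}.$$
Over $B^\circ$, it has the same divisor as the Riemann function $\theta(\tau,z+\zeta_\nu)$, where
$$\zeta_\nu=-\sum_i\Bigl(\nu_i+\frac12\Bigr)\frac{\log\eps_i}{2\pi{\rm i}}\,d_i.$$
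Where exactly one $\eps_i$ vanishes, it takes the form $\theta(z')+e^{2\pi{\rm i}z_9}\theta(z'+e)$, up to a unit and a change of coordinates. It is then nonzero, with reduced divisor. The {\em limit theta functions} of $T$ are the nonzero $\theta_\nu^0=\theta_\nu(0,\cdot)$.

Call $b$ {\em simple} if $\Gamma_b$ is smooth or has a single node. A dimension count shows that the other points have codimension $\ge2$. For $b$ simple, the curve $\tG_b$ is integral. This is clear if the node has corank 2, in which case $T_b$ is smooth. Otherwise, it follows from $H^0(\eta)=0$ and from the nonvanishing of the coboundary of $r_y$ in the proof of Lemma \ref{nodes}.

When $\Gamma_b$ is smooth, $J(T_b)$ is the Prym variety of $\tG_b\to\Gamma_b$. This identifies $V=H^1(\eta)$ with $\C^9$. At a simple point, the normalized Prym differentials specialize to a basis, and the period along a vanishing cycle becomes the residue at the node (\cite{fay}, Chapter III). By Hartogs' theorem, the identification extends over $B$, and at $b=0$ {\em the vector $d_i$ is proportional to $o_i$.}

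Up to a scalar, the second projection of $T$ gives the same identification. Indeed, the comparison is a holomorphic map to the affine variety ${\rm PGL}(V)$, defined on $|\cO_\Sigma(2,2)|$ outside codimension 2. It is constant and equivariant, hence trivial.

The matrices $d_i{}^td_i$ are independent by Lemma \ref{nodes}.a), so the period determines the $\pm d_i$. Rescaling the $\eps_i$ changes $\tau_0(0)$ by an arbitrary element of their span. Hence {\em two Verra solids with the same period have, for suitable choices, the same limit theta functions.}

\subsection{Pfaffians}
A {\em Prym sheaf} is a torsion-free sheaf $M$ of rank 1 on $\tG$, with a perfect symmetric $\cO_\Gamma$-bilinear pairing $\langle\ ,\ \rangle:M\times M\to\omega$ for which $\eta$ acts by skew operators. The map $u\mapsto\langle us,t\rangle$ defines a section $s\wedge t$ of $\eta\otimes\omega$. A line bundle with norm $\omega$ is a Prym sheaf, for which $\langle s,t\rangle$ and $s\wedge t$ are the invariant and anti-invariant parts of $s\cdot\sigma t$.

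For $v\in V=H^1(\eta)$, set $M_v=M\otimes\exp(v)$. By duality, the cohomology of a flat family of Prym sheaves is locally computed by a skew-symmetric matrix, which may be chosen to vanish at a given point (\cite{sor}). When $h^0(M)$ is even, we obtain a Pfaffian $\Pf_M(b,v)$, locally defined up to a unit. If $\Gamma_b$ is smooth, it defines a translate of the theta divisor (\cite{mum}).

It is not identically zero for any simple $b$. Indeed, twisting by $\tilde p-\sigma\tilde p$, with $\tilde p$ general, lowers a positive $h^0$ by one, and an even number of such twists lies in $\exp(V)$.

\begin{prop}\label{pf}
{\rm a)} For any family $M$ of even invertible Prym sheaves over $B$, there are $\nu$ and a holomorphic map $z_0$ such that $\Pf_M(b,v)=\theta_\nu(b,z_0(b)+v)$ up to a unit.

{\rm b)} Assume $\theta^0_\nu(z_0)\ne0$, and let $S\subset B$ be a small general $2$-dimensional ball through $0$. There is a flat family $M$ of Prym sheaves over $S$, invertible away from the points of corank $3$, such that $\Pf_M(b,v)=\theta_\nu(b,z_0+v)$ up to a unit.
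\end{prop}

\begin{proof}
a) Where $\Gamma_b$ is smooth, $\Pf_M$ has the divisor of $\theta(\tau,v+\zeta(b))$ for a multivalued function $\zeta$. Near a simple point, $M$ is the product of a pull-back from $\Gamma_b$ and a line bundle of degree 0. Hence $M_{v(b)}$ is $\sigma$-invariant for some holomorphic $v(b)$, and the divisor is symmetric about $v(b)$. Thus $\zeta$ is the sum of a holomorphic function and a half-period $(\alpha+\tau\beta)/2$, with $\alpha,\beta\in\Z^9$. In particular, it extends over $B^\circ$.

Going around $\{\eps_i=0\}$ translates the divisor by $(d_i\cdot\beta+1)d_i/2$. As $d_i$ is primitive, $d_i\cdot\beta$ is odd, say $-2\nu_i-1$. Then $z_0=\zeta-\zeta_\nu$ is single-valued and extends holomorphically to $B$. The two divisors in the statement agree over $B^\circ$, and neither has a component over $\{\eps_i=0\}$. They are therefore equal.

b) All points of $S^*=S\smallsetminus\{0\}$ are simple. Choose a family $M'$ as in a), for example $\pi^*\cO(1)(D)$ for a suitable lift $D$ of a line section. Let $\nu'$ be its index. Near any point of $S^*$, the function $\zeta_\nu-\zeta_{\nu'}$ is holomorphic modulo $\tau\Z^9$, again because the $d_i$ are primitive. Twisting $M'$, we obtain locally on $S^*$ line bundles $M_b$ with the required Pfaffian. Their isomorphism classes are well defined, and $h^0(M_b)=0$.

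Let $\tilde p_b$ be a section of the smooth locus of the family $\widetilde\cC\to S$ of the curves $\tG_b$. The unique divisors $D_b\in|M_b(\tilde p_b)|$ sweep out a surface in $\widetilde\cC\smallsetminus\tG_0$. By the Remmert--Stein theorem, it extends across the curve $\tG_0$. The threefold $\widetilde\cC$ is smooth away from the points of corank 3, so the coherent sheaf $\cO(D-\tilde p)$ is invertible there.

A vector bundle on $S^*$ which extends coherently to $S$ is trivial. The pairings can therefore be chosen globally over $S^*$, and the Beilinson resolution of $\pi_*\cO(D-\tilde p)$ on $\P^2\times S^*$ is a matrix $\cO(-2)^{12}\to\cO(-1)^{12}$. This matrix extends over $S$, and its determinant is $f^2$ times a unit. Its cokernel $M$ is flat over $S$ and Cohen--Macaulay. The action of $\eta$ and the perfect pairing extend to $M$, because $\Gamma_0$ has codimension 2. For the same reason, $M$ agrees with $\cO(D-\tilde p)$ wherever the latter is invertible, and the equality of divisors extends over $0$.
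\end{proof}

\section{Singularities of the theta divisor}

\subsection{The tangent cones lie in $N_T$}\label{upper}
Represent $v\in H^1(\eta)$ by a $(0,1)$-form supported in the smooth locus, so that $M_v$ is defined by the operator $\db+v$. The skew-symmetric matrix on $H^0(M)$ has linear term $\int\langle vs,t\rangle=(s\wedge t)(v)$. If this term vanishes at $v$, solving $(\db+v)s=0$ to the next order shows that the quadratic term is
\begin{equation}\label{massey}
-\int\langle vs_1,t\rangle,\qquad\hbox{where }\db s_1=vs.
\end{equation}

In local coordinates on $\P^2$, let $\nabla=f_{u_2}\partial_{u_1}-f_{u_1}\partial_{u_2}$. We use this vector field to trivialize $\omega$. On the total curve over $B$, the sheaf $S^2\eta$ is the ideal of the $2\times2$ minors of $q$. The field $\nabla$ maps $\cO$ into $S^2\eta$. It acts on $\eta$, since the cover is normal and \'etale in codimension 1. Where $M$ is invertible, we trivialize it by a section of norm 1 and set
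$$\Wr(s,t)=\langle\nabla s,t\rangle-\langle s,\nabla t\rangle\in S^2\eta.$$
This commutes with base change. For $\varphi\in\cO$, we have
\begin{equation}\label{wr}
\Wr(\varphi t,t)=\langle t,t\rangle(F_{u_2}\varphi_{u_1}-F_{u_1}\varphi_{u_2}).
\end{equation}

In the next lemma, the family is that of Proposition \ref{pf}.b), twisted by any element of $V$.

\begin{lemm}\label{wron}
Assume that, on the central fiber, $H^0(M)$ has a basis $(s,t)$ with $s\wedge t=0$. Let $Q$ be the quadratic term of $\Pf_M(0,\cdot)$. Away from the points of corank $3$, we have $\mu(Q)=\kappa\Wr(s,t)$ in $S^2\eta$, for a constant $\kappa$.
\end{lemm}

\begin{proof}
Let $\Xi\subset S\times V$ be the germ of the divisor of $\Pf_M$. It is flat over $S$, with reduced fibers over $S^*$ (\S\ref{lim}). The sections $s$ and $t$ extend over $\Xi$. So do $h=s\wedge t$ and the quadratic Taylor term $Q$ in the direction of $V$.

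At a general point of any component of $\Xi$, the curve $\Gamma_b$ is smooth and its Prym variety is indecomposable (\cite{mum}). The Gauss map is then dominant, so $h$ has simple zeros. Let $p$ be one of them, with local coordinate $u$. After a unimodular change of basis, $s$ vanishes at both points over $p$.

Evaluation at $p$ is represented by $v=\iota\,\db\varrho/u$, where $\varrho$ is a cut-off function and $\iota=\pm1$ on the two sheets. We may take $s_1=\iota\varrho s/u$ in (\ref{massey}). Up to a universal constant, this gives $Q(v)=\Res_p(\langle s,t\rangle/u^2)$, which is the value of $\Wr(s,t)$ at $p$.

On the total curve over $\Xi$, the meromorphic section $(\mu(Q)-\kappa\Wr(s,t))/h$ of $\eta$ is thus regular along the horizontal zeros of $h$. There are no other zeros in codimension 1, since over $S^*$ the curves are integral and the fibers of $\Xi$ are reduced. As $\eta$ is Cohen--Macaulay, the section is regular. As $S^2\eta$ is torsion-free over $\Xi$ (\S\ref{cover}), we get $\mu(Q)-\kappa\Wr(s,t)\in h\cdot\eta$. We now restrict to the origin, where $h=0$.
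\end{proof}

\begin{prop}\label{up}
Let $z$ be a singular point of the divisor of a limit theta function. Either $z$ is a center of symmetry of this divisor, or the Hessian $Q$ at $z$ lies in $N_T$.
\end{prop}

\begin{proof}
By Proposition \ref{pf}.b), the point $z$ corresponds to a Prym sheaf $M$. If $h^0(M)\ge6$, we have $Q=0$. If $h^0(M)=4$, the quadric $Q$ is the Pfaffian of the matrix $(s_i\wedge s_j)$. For local sections of the family over $S$, this Pfaffian is zero in the torsion-free sheaf $S^2\eta$, by the Pl\"ucker relation. Hence $Q\in\ker\mu\subset N_T$.

Otherwise, $H^0(M)$ has a basis $(s,t)$ with $s\wedge t=0$. Its Gram matrix is a symmetric $2\times2$ matrix $C$ of cubic forms. On $\Gamma$, we have $\det C=-(s\wedge t)^2=0$, so $\det C$ is a constant multiple of $f$.

{\em Assume $\det C\ne0$.} The $\cO_\Gamma$-module $L$ generated by $s$ and $t$ has rank $\le1$ and maps onto the image of $C$. It is therefore isomorphic to this image. Since $(C,\adj C)$ is a matrix factorization of $f$, the pairing on $L$ is perfect, and $M=L\oplus L^\perp$. Generically, $L^\perp=\eta L$, so the involution $\Id\oplus(-\Id)$ anticommutes with $\eta$. Thus $M\simeq\sigma^*M$ and $M_v\simeq\sigma^*M_{-v}$. The point $z$ is a center of symmetry.

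{\em Assume $\det C=0$.} Then $C=\ell\cdot(m_im_j)$, where $m_1$ and $m_2$ are either constants or independent linear forms. In the first case, set $\xi=0$. In the second case, $\ell$ is linear and we set $\xi=\pm\ell\,\partial_p\in\gl(U_1)$, where $p=m_1\wedge m_2$. The vector field $\xi$ vanishes wherever $C$ does.

At a general point of any component of $\Gamma$, the sections $s$ and $t$ are proportional, with ratio $m_1/m_2$ unless $C$ vanishes on this component. With the appropriate sign, (\ref{wr}) gives $\Wr(s,t)=\xi F$ there. By Lemma \ref{wron}, $\mu(Q)-\kappa\,\xi F$ is a torsion section of $(S^2\eta)(6)$. We check in \S\ref{tors} that it is zero. Since $\ker\mu\subset N_T$, this proves $Q\in N_T$.
\end{proof}

\subsection{The tangent cones span $N_T$}\label{lower}
Let $\ell$ be a line transverse to $\Gamma$. The 6-dimensional space $E=H^0(\eta(2)|_{\ell\cap\Gamma})$ carries the quadratic form $\sum\Res(\varphi^2/\ell)$. There is an exact sequence
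$$0\to U_2^\vee\to E\to U_2\to0,$$
and $U_2^\vee$ is isotropic by the residue theorem. A lift $D\subset\tG$ of $\ell\cap\Gamma$ trivializes $\eta$ at these six points. The conics then define another isotropic 3-space $\Lambda_D\subset E$.

The sections of $\pi^*\cO(1)(D)$ are those of $\cO(2)\oplus\eta(2)$ which vanish on $\sigma D$. They form a space of dimension $3+\dim(\Lambda_D\cap U_2^\vee)$. We call $D$ {\em transverse} if $\Lambda_D\cap U_2^\vee=0$.

Let $D$ be transverse, and let $p=m_1\wedge m_2$ be a smooth point of $\Gamma$ outside $\ell$, with lift $\tilde p$. As in \cite{ver}, consider the Prym sheaf
$$M=\pi^*\cO(1)(D+\tilde p-\sigma\tilde p).$$
By Riemann--Roch and duality, $H^0(M)$ has basis $(m_1e,m_2e)$, where $e$ has divisor $D+\tilde p-\sigma\tilde p$ and $\langle e,e\rangle=\ell$. The sheaf $M$ deforms over $B$. By Proposition \ref{pf}.a), it defines a singular point of some $\theta^0_\nu$. Up to a scalar, the Hessian there is
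\begin{equation}\label{QD}
Q_{p,D}(v)=\int m_2v\beta,
\end{equation}
where $\beta$ is the smooth section of $\eta(2)$ such that $\db\beta=\ell m_1v$ and $\beta|_{\ell\cap\Gamma}\in\Lambda_D$. Indeed, we can add a conic to $\beta$ so that it vanishes on $\sigma D+\sigma\tilde p$. Multiplying the sum by $e/\ell$ gives the section $s_1$ of (\ref{massey}).

\begin{prop}\label{low}
The $Q_{p,D}$ span the space of quadrics whose restriction to $\Sigma$ lies in $\gl(U_1)F$.
\end{prop}

\begin{proof}
The residue computation of \S\ref{resid} shows that, up to a nonzero constant,
\begin{equation}\label{QS}
Q_{p,D}|_\Sigma=\ell\,\partial_pF-\ell(p)F.
\end{equation}
These forms span $\gl(U_1)F$. It remains to show that transverse lifts exist and that the span contains $I$.

Fix $\ell$. The isotropic 3-spaces from the family which does not contain $U_2^\vee$ form a $\P^3$. Those transverse to $U_2^\vee$ form the complement of a plane, which is an affine space over $\wedge^2U_2^\vee$. The $\Lambda_D$ in this $\P^3$ are permuted by the even sign changes of the six coordinates of $E$.

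The quadrics on $\P^3$ are spanned by the Pl\"ucker coordinates. Under this group, they decompose into ten distinct characters, indexed by the partitions of the six points into two triples. Every Pl\"ucker coordinate of $\Lambda_D$ is a nonzero Vandermonde determinant. Hence no quadric contains all the $\Lambda_D$. In particular, the transverse ones do not lie in a plane, so their differences $\alpha$ span $\wedge^2U_2^\vee$.

In (\ref{QD}), the restriction of $\beta$ is the lift to $\Lambda_D$ of $m_1v\in U_2$. Therefore
$$Q_{p,D}(v)-Q_{p,D'}(v)=\alpha(m_1v,m_2v).$$
As $p$ and $\alpha$ vary, these $2\times2$ minors span $I$.
\end{proof}

\subsection{Fibers of the period map}

\begin{theo}\label{torelli}
Let $T\subset\P^2\times\P^2$ be a hypersurface of bidegree $(2,2)$ with at most nodes. The space $N_T$ is spanned by the Hessians of the limit theta functions of $T$ at the singular points of their divisors which are not centers of symmetry. Two such hypersurfaces with the same period differ by an automorphism of $\P^2\times\P^2$.
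\end{theo}

\begin{proof}
The span is contained in $N_T$ by Proposition \ref{up}. If a connected family of points consists of centers of symmetry of a divisor, their differences lie in the identity component of its stabilizer. The Hessians at these points are then proportional. By (\ref{QS}), this does not happen for the $Q_{p,D}$ when $p$ is fixed and $\ell$ varies in an open set. The span therefore contains $Q_{p,D}$ for a dense set of $D$, hence for all transverse $D$. By Proposition \ref{low}, applied to both projections, it is $N_T$.

The last statement now follows from \S\ref{lim} and Theorem \ref{reco}.
\end{proof}

\begin{theo}\label{main}
Let $X$ and $X'$ be nodal GM threefolds, with Lagrangians $A$ and $A'$. Then $\wp(X)=\wp(X')$ if and only if $A'$ is equivalent to $A$ or to $A^\perp$.

The fiber of $\wp$ through $X$ consists exactly of the nodal threefolds in the two families
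$$(X_{A,V_5})_{V_5\in Y_A}\qquad\hbox{and}\qquad(X_{A^\perp,V_5})_{V_5\in Y_{A^\perp}}.$$
They are parametrized by dense open subsets of the surfaces $Y_A$ and $Y_{A^\perp}$.
\end{theo}

\begin{proof}
The condition is sufficient by Proposition \ref{XT}.a). Conversely, assume that the periods are equal. By Proposition \ref{XT}.b) and Theorem \ref{torelli}, some $T_{A,w}$ and $T_{A',w'}$ differ by an automorphism of $\Sigma$. By \S\ref{lag}, the Lagrangian $A'$ is equivalent to $A$ if this automorphism preserves the factors, and to $A^\perp$ if it exchanges them. The rest follows from Lemma \ref{good}.b) and Proposition \ref{dict}.
\end{proof}

\begin{rema}
For a general threefold with one node, the abelian part of the period already determines the fiber (\cite{dim}, \S7.3). This can fail with more nodes. Take $F=a_1(x)b_1(y)+a_2(x)b_2(y)$, where the $a_i$ and $b_i$ are general conics. These solids have three moduli, and their 16 nodes span $\P(V)$. The vanishing cycles then span $\C^9$, so the abelian part is zero. Theorem \ref{main} still applies to the corresponding threefolds with 17 nodes.
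\end{rema}

\section{Appendix: explicit computations}

\subsection{The points of corank at least 2}\label{local}
We work in the completed local ring of a point of $\Gamma$.

In corank 2, we split off a square from $q$ and are left with a binary form $q_2=cy_1^2-2by_1y_2+ay_2^2$. The singular points of $T$ in this fiber are the base points of the system of binary quadrics given by the linear part of $q_2$. Since they are nodes, this system is $\langle y_1^2,y_2^2\rangle$, $\langle y_1y_2,y_2^2\rangle$, or $\langle y_1y_2\rangle$. There are 0, 1, or 2 nodes respectively.

The nondegeneracy of the nodes and completion of squares give the following normal forms. The generators $\alpha$ and $\gamma$ of $\eta$ are the classes of $y_1$ and $y_2$, and $\alpha^2,\alpha\gamma,\gamma^2\in S^2\eta$ map to $a,b,c\in\cO_\Gamma$.
$$\begin{array}{c|c|c|c|c|c}
\Gamma&(a,b,c)&{\rm wt}(u_1,u_2,\alpha,\gamma)&{\rm wt}\,\nabla&\hbox{torsion of }S^2\eta&m\\\hline
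A_1&(u_1,0,u_2)&(2,2,1,1)&0&\alpha\gamma&2\\
A_2&(u_1,u_2,u_1^2)&(2,3,1,2)&1&\gamma^2-u_1\alpha^2&4\\
A_3&(u_2^2,u_1,u_2^2)&(2,1,1,1)&1&\alpha^2-\gamma^2,\ u_2(\alpha^2-\gamma^2)&3
\end{array}$$
The fifth column is a basis of the torsion, as one sees by comparing the Hilbert series given by (\ref{sym}) with that of the ideal $(a,b,c)$. The highest weight of a torsion element is $m={\rm wt}\,\alpha+{\rm wt}\,\gamma+{\rm wt}\,\nabla$.

In corank 3, the solid contains a plane. Its singular points there are nodes exactly when the linear part of $q$ is a pencil of conics with four distinct base points. We can then diagonalize $q$, and the three entries have pairwise independent linear parts. The torsion of $S^2\eta$ has basis $(y_iy_j)_{i<j}$. The nodes are $(\pm c_1:\pm c_2:\pm c_3)$, with all $c_i\ne0$.

\subsection{End of the proof of Proposition \ref{up}}\label{tors}
We show that the torsion section $R=\mu(Q)-\kappa\,\xi F$ vanishes at each of these points.

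{\em Corank 3.} The function $\theta_\nu^0$ is killed by $(\partial_{d_i}-2\pi{\rm i}\nu_i)(\partial_{d_i}-2\pi{\rm i}(\nu_i+1))$. Hence $Q(d_i)=0$, and $R$ vanishes at the nodes (\S\ref{lim}). A combination of the $y_iy_j$ which vanishes at the four nodes is zero.

{\em Corank 2.} Here $R=\kappa(\Wr(s,t)-\xi F)$ by Lemma \ref{wron}. If $C$ does not vanish at the point, one of the sections, say $t$, is a unit. Since $s\wedge t=0$, the ratio $s/t=m_1/m_2$ lies in $\cO_\Gamma$, and (\ref{wr}) gives $R=0$.

Otherwise, $s$, $t$, and $\xi$ vanish at the point. We claim that ${\rm wt}\,s+{\rm wt}\,t>{\rm wt}\,\alpha+{\rm wt}\,\gamma$ in a suitable basis, where ${\rm wt}$ denotes the weight of the leading term. If not, the leading terms in a suitable basis are:
\begin{itemize}
\item $\alpha$ and $\gamma$, in type $A_1$;
\item $\alpha$ and a nonzero combination of $\gamma$ and $u_1$, in type $A_2$;
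\item two independent combinations of $\alpha$, $\gamma$, and $u_2$, in type $A_3$.
\end{itemize}
In the last two cases, the equation $s\wedge t=0$ excludes the terms $u_1$ and $u_2$. We may thus assume that the leading terms are $\alpha$ and $\gamma$. The leading term of $\det C$ is then $ac-b^2\ne0$. This contradiction proves the claim.

It follows that $\Wr(s,t)$ has only terms of weight $>m$. The same holds for $\xi F\in(u_1,u_2)\cdot(F_{u_1},F_{u_2})$, except possibly for a multiple of $u_2\alpha\gamma$ in type $A_3$. This element is not torsion, so $R$ has no term of weight $\le m$. Hence $R=0$.

\subsection{Proof of formula (\ref{QS})}\label{resid}
Let $v=x\otimes y$ be general. Choose $m_1$, $m_2$, and a third linear form $m_3$ so that $p=m_1\wedge m_2$ and $x=m_2\wedge m_3$. Set $l=q(x)y\in H^0(\eta(2))$ and $r=l/(m_2m_3)$. By the Koszul resolution of $x$, the class $v$ is represented, up to a constant, by $r\,\db\varrho$. Here $\varrho$ is a cut-off function around $\Gamma\cap\{m_2=0\}$.

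Then $m_2v=\db(\varrho m_2r)$. Up to a constant, Stokes' formula turns (\ref{QD}) into
$$\sum_{\Gamma\cap\{m_2=0\}}\Res\,(\ell m_1m_2r^2).$$
Since $l^2={}^tl(\adj q)l$, this is, up to sign, the sum of the residues of $\ell m_1({}^tlq^{-1}l)/m_3^2$ on the line $\{m_2=0\}$ at the zeros of $f$. The only other pole on this line is $x$. Parametrize the line by $x+up$. The factors $\det(m_1,m_2,m_3)$ cancel, and the residue at $x$ is, up to sign,
$$\frac d{du}\Bigl(\ell(x+up)\;{}^tl\,q(x+up)^{-1}l\Bigr)\Big|_{u=0}=\ell(p)F(x,y)-\ell(x)\,\partial_pF(x,y).$$

\end{document}
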